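\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\na}{\nabla}
\newcommand{\de}{\partial}
\newcommand{\en}{\mathsf e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title{Blow-up rate and motion of bubbles\\ for the two-dimensional parabolic Gel'fand problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The equation $u_t=\Delta u+\la e^u$ is considered in an arbitrary smooth bounded planar domain. We prove that every finite-time blow-up is of type I and stays away from the boundary, with no symmetry, monotonicity or convexity assumption. Thus the bubbles of the stationary problem never produce a singularity. We also prove that, as $\la\to0$, long-lived solutions with energy $O(|\log\la|)$ consist of bubbles of mass $8\pi$ which move by the gradient flow of the point vortex Hamiltonian, and that every trajectory of this flow occurs.
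\end{abstract}

\section{Introduction}

This paper deals with the parabolic Gel'fand problem
\begin{equation}\label{P}
\left\{\begin{array}{ll}
u_t=\Delta u+\la e^u&\text{in }\Om\times(0,T),\\
u=0&\text{on }\de\Om\times(0,T),\\
u(\cdot,0)=u_0\in L^\infty(\Om),
\end{array}\right.
\end{equation}
in a smooth bounded domain $\Om\subset\R^2$, with $\la>0$. It is the basic model for the ignition of a solid fuel (see \cite{BE}). Here $T\in(0,\infty]$ is the maximal existence time. The solution is bounded below, and its maximum tends to $+\infty$ as $t\to T$ if $T<\infty$. Problem \eqref{P} is the gradient flow of
\[
E(u)=\int_\Om\Big(\frac12|\na u|^2-\la e^u\Big)dx .
\]

The concentration of steady states is well understood. Let $G(x,y)=\frac1{2\pi}\log\frac1{|x-y|}+K(x,y)$ be the Dirichlet Green function, let $R(x)=K(x,x)$, and put
\[
H^m(x_1,\dots,x_m)=\frac12\sum_jR(x_j)+\frac12\sum_{i\ne j}G(x_i,x_j).
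\]
Nagasaki and Suzuki \cite{NS} proved that steady states with $\la\to0$ and bounded mass satisfy $\la e^u\rightharpoonup8\pi\sum_{j=1}^m\delta_{\ka_j}$ along a subsequence, where $\ka=(\ka_1,\dots,\ka_m)$ is a critical point of $H^m$. Each atom is a \emph{bubble}, that is, a rescaled solution of $-\Delta U=e^U$ in $\R^2$. Non-degenerate critical points do generate such solutions \cite{BP}, and Gladiali, Grossi, Ohtsuka and Suzuki \cite{GGOS} showed that their Morse index is $m+\mathrm{ind}(-H^m)(\ka)$.

The Morse index is a local piece of information on the flow \eqref{P}. We address two global questions about this flow. Can it become singular by concentrating a bubble? Does $H^m$ govern the bubbles when they are out of equilibrium?

The first question concerns the blow-up rate. Blow-up is of \emph{type I} if $(T-t)e^u$ is bounded, whereas a collapsing bubble has a width much smaller than $\sqrt{T-t}$ and violates this bound. For subcritical powers the type I estimate goes back to Giga and Kohn \cite{GK2}. In critical problems bubbling is a real mechanism of blow-up. It occurs for the harmonic map flow \cite{CDY}, for the Keller--Segel system \cite{HV2} and for the energy-critical heat equation \cite{Sch}, although not for positive solutions of the last one in dimension at least seven \cite{WW}. For the exponential nonlinearity, the type I estimate is known for solutions increasing in time in convex domains \cite{FM}, in one dimension \cite{HV1}, and for classes of radial solutions (see \cite{FP,Sou}). To our knowledge it has remained open for general solutions in the plane, even in a disc. Our main result settles it.

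\begin{theorem}\label{t1}
Let $\|u_0\|_\infty\le A$. There is $C=C(\Om,\la,A)$ such that
\begin{equation}\label{typeI}
\la e^{u(x,t)}\le C\Big(1+\frac1{T-t}\Big)\quad\text{in }\Om\times(0,T),
\end{equation}
where $1/\infty=0$. The time $T\in(0,\infty]$ depends continuously on $u_0\in L^\infty(\Om)$. If $T<\infty$, the blow-up set is a non-empty compact subset of $\Om$, and as $t\to T$,
\begin{itemize}
\item[$i)$] $\max u(\cdot,t)=\log\frac1{T-t}+O(1)$;
\item[$ii)$] $u(a+y\sqrt{T-t},t)+\log(\la(T-t))\to0$ locally uniformly in $y\in\R^2$, for every blow-up point $a$;
\item[$iii)$] $E(u(t))\to-\infty$.
\end{itemize}
\end{theorem}

For the second question we take $\la_n\to0$ and set $L_n=\log(1/\la_n)$. A steady state with $m$ bubbles has energy close to $8\pi mL_n$, and $L_n$ is also the time scale on which bubbles move.

\begin{theorem}\label{t2}
Let $u_n$ solve \eqref{P} with $\la=\la_n$, initial value in $H^1_0\cap L^\infty$ and maximal time $T_n$. Assume that
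\[
E(u_n(0))\le C_0L_n,\qquad \liminf T_n/L_n\ge\Sigma\in(0,\infty].
\]
Along a subsequence there are $0=\sigma_0<\dots<\sigma_l=\Sigma$ and integers $m_1>\dots>m_l\ge0$ with the following property. On $I=(\sigma_{i-1},\sigma_i)$ there are $m=m_i$ pairwise distinct points $\ka_j(\sigma)\in\Om$ such that
\begin{equation}\label{ode}
\frac{d\ka}{d\sigma}=8\pi\na H^m(\ka),
\end{equation}
$E(u_n(L_n\sigma))/L_n\to8\pi m$ for every $\sigma\in I$, and
\begin{equation}\label{conv}
\la_ne^{u_n(\cdot,L_n\sigma)}\rightharpoonup8\pi\sum_{j=1}^m\delta_{\ka_j(\sigma)}\quad\text{as measures on $\overline\Om$, for a.e. }\sigma\in I.
\end{equation}
\end{theorem}

\begin{theorem}\label{t3}
Let $m\ge1$, $\Sigma<\infty$, and let $\ka$ solve \eqref{ode} on $[0,\Sigma]$, with pairwise distinct points in $\Om$. For any $\la_n\to0$ and $n$ large there are solutions $u_n$ of \eqref{P} with $\la=\la_n$ and $T_n>L_n\Sigma$ such that \eqref{conv} holds on $(0,\Sigma)$ along a subsequence.
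\end{theorem}

\begin{remark}
Theorem \ref{t2} requires no preparation of the initial data. For time-independent solutions it gives back the condition $\na H^m(\ka)=0$. It also gives a dynamical reading of the formula of \cite{GGOS}: the term $\mathrm{ind}(-H^m)$ counts the unstable directions of \eqref{ode}. The other $m$ directions correspond to the heights of the bubbles, which we have to tune in the proof of Theorem \ref{t3}. We do not describe the transitions at the times $\sigma_i$.
\end{remark}

\begin{remark}
The energy used by Giga and Kohn is not bounded below for the exponential nonlinearity. We use instead a localized energy $J$, in the spirit of Struwe's inequality \cite{St} for harmonic maps. It produces no boundary term, but it is not monotone, because the energy density changes sign. The main new point is that $J$ cannot increase once it is large (Proposition \ref{key}). Since a bubble has infinite Dirichlet energy in $\R^2$, the resulting bound prevents its formation. Once \eqref{typeI} and a gradient bound are known, $ii)$ follows by the method of \cite{GK1,Liu}.
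\end{remark}

\begin{remark}
Theorem \ref{t2} is a counterpart of the motion law for Ginzburg--Landau vortices \cite{Lin,JS,BOS}. From that theory we take the idea of following the energy density on a logarithmic time scale. We combine it with the symmetrization of the Green function used by Senba and Suzuki \cite{SS} in chemotaxis. Unlike those vortices, bubbles are unstable and nearby solutions blow up. This is why Theorem \ref{t3} needs Theorem \ref{t1}.
\end{remark}

Section \ref{s2} collects estimates at a fixed time. The localized energy is studied in Section \ref{s3}, and the three theorems are proved in Section \ref{s4}. Some facts on the Green function are placed in the appendix.

\section{Preliminaries and elliptic estimates}\label{s2}

\subsection{Estimates of the mass}

We write $f=\la e^u$, $\en=\frac12|\na u|^2-f$ and $M=\int_\Om f$. At each positive time a solution of \eqref{P} is smooth in $\overline\Om$ and solves
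\begin{equation}\label{ell}
-\Delta u=f-h\ \text{ in }\Om,\qquad u=0\ \text{ on }\de\Om,
\end{equation}
with $h=u_t$. We extend $u,f,h$ by zero outside $\Om$ and write $\|\cdot\|$ for the norm of $L^2(\Om)$. A \emph{cut-off for} $B_r(a)$ is a smooth function $0\le\zeta\le1$, equal to $1$ on $B_r(a)$ and supported in $B_{2r}(a)$, with $|\na\zeta|\le C/r$.

We shall use the following known results.
\begin{itemize}
\item[(M)] \cite{Mo} For $v\in H^1_0(\Om)$, $\log\int_\Om e^v\le\frac1{16\pi}\|\na v\|^2+C$. In particular, a local $H^1$ bound on $v$ gives local $L^q$ bounds on $e^v$ for all $q<\infty$.
\item[(BM1)] \cite[Theorem 1]{BM} If $p$ solves $-\Delta p=g$ in $\omega\subset B_1$, $p=0$ on $\de\omega$, and $\|g\|_{L^1}\le\pi$, then $\int_\omega e^{2|p|}\le C$.
\item[(BM2)] \cite[Theorem 3]{BM} If $p_n\ge0$ solve $-\Delta p_n=V_ne^{p_n}$ in a disc, with $0\le V_n\le C$ and $\int e^{p_n}\le C$, then a subsequence of $p_n$ is locally bounded.
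\item[(CL)] \cite{CL} If $-\Delta U=e^U$ in $\R^2$ and $\int e^U<\infty$, then $\int e^U=8\pi$.
\end{itemize}

For $Y\in C^1(\overline\Om;\R^2)$ put $S_Y=DY(\na u,\na u)-\frac12|\na u|^2\dv Y$. This vanishes where $Y$ is holomorphic. Multiplying \eqref{ell} by $Y\cdot\na u$ we get
\begin{equation}\label{rel}
\int_\Om\big(f\dv Y+S_Y+h\,Y\cdot\na u\big)=\int_{\de\Om}\Big(\frac12u_\nu^2+\la\Big)Y\cdot\nu .
\end{equation}
If $Y$ is tangent to $\de\Om$, then $\int S_Y=\int(f-h)Y\cdot\na u$, and Green's representation turns \eqref{rel} into
\begin{equation}\label{sym}
-\int_\Om h\,Y\cdot\na u=\int_\Om f\dv Y+\frac12\iint G_Y(x,y)(f-h)(x)(f-h)(y)\,dx\,dy,
\end{equation}
where $G_Y(x,y)=Y(x)\cdot\na_xG+Y(y)\cdot\na_yG$.

\begin{lemma}\label{mass}
There are $C,r_0>0$, depending only on $\Om$, such that every smooth solution of \eqref{ell} has the following properties. All discs are centred at $a$.
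\begin{itemize}
\item[$i)$] For all $a\in\R^2$ and $r>0$, $\displaystyle\int_{B_r}f\le C\big(1+\|\na u\|_{L^2(B_{2r})}+r\|h\|_{L^2(B_{2r})}\big)$.
\item[$ii)$] If $B_{2r}\subset\Om$, $\displaystyle\int_{B_r}f\le C\big(\|\na u\|_{L^2(B_{2r}\setminus B_r)}+r\|h\|_{L^2(B_{2r})}\big)$.
\item[$iii)$] If $a\in\de\Om$ and $r\le r_0$, $\displaystyle\int_{B_r}f\le C\int_{B_{2r}\setminus B_r}(|\na u|^2+f)+C\int_{B_{2r}}|x-a||h||\na u|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta$ be a cut-off for $B_r$. Testing \eqref{ell} with $\zeta$ gives $ii)$.

In $i)$ we may assume $r\le\diam\Om$: for larger $r$, either $B_r$ misses $\Om$ or $B_{2r}$ contains it. Let $X=\|\na u\|_{L^2(B_{2r})}+r\|h\|_{L^2(B_{2r})}$. Extend $\nu$ smoothly to $\overline\Om$ and take $Y=r\zeta^2\nu$ in \eqref{rel}. Since $|DY|\le C\zeta$, we obtain $r\int_{\de\Om}\zeta^2u_\nu^2\le C(X^2+\int\zeta f)$. Testing \eqref{ell} with $\zeta$ then gives
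\[
\int\zeta f\le CX+\int_{\de\Om}\zeta|u_\nu|\le CX+C\Big(X^2+\int\zeta f\Big)^{1/2},
\]
and $i)$ follows.

For $iii)$ take $Y=\zeta Y_a$ in \eqref{rel}, with the field $Y_a$ of the appendix. It is holomorphic and tangent to $\de\Om$, and near $a$ it satisfies $|Y_a|\le C|x-a|$ and $\dv Y_a\ge1$.
\end{proof}

\begin{corollary}\label{glob}
For solutions of \eqref{ell},
\begin{equation}\label{M1}
M\le C(\Om)\big(1+\sqrt{E^+}+\|h\|\big).
\end{equation}
If $L=\log(1/\la)\ge1$ and $E\le C_0L$, then
\begin{equation}\label{M2}
M\le C(\Om,C_0)(1+\|h\|).
\end{equation}
For solutions of \eqref{P},
\begin{equation}\label{Elow}
E(u(t))\ge-C(\Om)\Big(1+\frac1{T-t}\Big).
\end{equation}
\end{corollary}

\begin{proof}
Lemma \ref{mass} $i)$ and $\|\na u\|^2=2E+2M$ give \eqref{M1}. This proves \eqref{M2} when $\|h\|\ge\sqrt L$. Otherwise $\|\na u\|^2\le CL$, so $\int fu=\|\na u\|^2+\int hu\le CL$. As $fu=Lf+f\log f\ge Lf-1$, we get $M\le C$.

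Finally, $-E\le M$ and $E'=-\|u_t\|^2$. By \eqref{M1}, $E'\le-cE^2$ as soon as $E\le-C$. Since $E$ is finite before $T$, \eqref{Elow} follows.
\end{proof}

\subsection{The case $\la\to0$}

\begin{proposition}\label{quant}
Let $(u_n,h_n)$ solve \eqref{ell} with $\la_n\to0$, $\|h_n\|\le C$ and $E(u_n)\le C_0L_n$. Along a subsequence there are $m\ge0$ points $\ka_j\in\overline\Om$, not necessarily distinct, such that both $f_n$ and $\en_n/L_n$ converge to $8\pi\sum_j\delta_{\ka_j}$ as measures on $\overline\Om$.
\end{proposition}

\begin{proof}
We drop the index $n$. By \eqref{M2}, $M\le C$ and $\|\na u\|^2\le CL$. Moreover
\begin{equation}\label{rep}
u(x)=\int G(x,y)f(y)\,dy+O(1),\qquad0\le G(x,y)\le\frac1{2\pi}\log\frac{\diam\Om}{|x-y|}.
\end{equation}
In particular $u$ is bounded below, and bounded in $L^2$.

\emph{Step 1: location of the mass.} Let $\rho=\la^\varepsilon$, with $\varepsilon>0$ small and fixed, and suppose $\int_{B_{3\rho}(x)}f\le\pi$. On $B_{2\rho}(x)$, the mass outside $B_{3\rho}(x)$ contributes at most $C\log(1/\rho)$ to \eqref{rep}. Applying Jensen's inequality to the remaining part, we find $\|f\|_{L^2(B_{2\rho}(x))}\le C\la\rho^{-C}\le1$. Then \eqref{rep} gives $f(x)\le C\la\rho^{-C}\le\la^{1/2}$.

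The other points $x$ are covered by a bounded number of discs of radius $6\rho$, each of mass at least $\pi$. Pass to a subsequence along which $\log d/\log\la$ converges in $[0,\infty]$ whenever $d$ is the distance between two centres, or between a centre and $\de\Om$. When the limit is positive, merge the two discs, or move the centre to $\de\Om$. We obtain $\beta>0$ and discs $B^j=B_{\la^{2\beta}}(x_j)$, $1\le j\le m$, such that
\[
f\le\la^{1/2}\ \text{ outside }\textstyle\bigcup B^j,\qquad\displaystyle\int_{B^j}f\to\mu_j\ge\pi,\qquad|x_i-x_j|=\la^{o(1)}\ \ (i\neq j),
\]
and either $x_j\in\de\Om$ or $\dist(x_j,\de\Om)=\la^{o(1)}$. Let $\ka_j=\lim x_j$.

\emph{Step 2: the masses.} Use \eqref{sym} with $Y=\zeta\na\varphi_{x_j}$, where $\zeta$ is a cut-off for $B_{\la^\beta}(x_j)$ and $\varphi_a$ is defined in the appendix. The left-hand side is $O(\la^\beta\sqrt L)$. By Lemma \ref{green}, $|G_Y|\le C\min\{1,\la^\beta/|x-y|\}$. Hence the terms containing $h$ tend to zero, and only $B^j\times B^j$ contributes to the limit of the double integral. On this set $G_Y\to0$ if $x_j\in\de\Om$, and $G_Y\to-1/(2\pi)$ otherwise. The first case gives $2\mu_j=0$ and is impossible. The second gives $2\mu_j=\mu_j^2/(4\pi)$, that is, $\mu_j=8\pi$.

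\emph{Step 3: the energies.} Let $\delta^{-2}=f(z)$ be the maximum of $f$ on $\overline{B^j}$, so that $\delta\le C\la^{2\beta}$. On any fixed disc, the functions $u(z+\delta y)-u(z)$ are eventually non-positive, vanish at $0$, and have Laplacian bounded in $L^2$. By Harnack's inequality a subsequence converges locally uniformly to a solution of $-\Delta U=e^U$ with finite mass. By (CL), this limit carries the whole mass $\mu_j$. Using $f\le\delta^{-2}$ on $B^j$, and $K(z,\cdot)=o(L)$ there, we deduce from \eqref{rep} that
\[
L+2\log\frac1\delta=u(z)=(4+o(1))\log\frac1\delta+o(L).
\]
Thus $u(z)=(2+o(1))L$. Since $-C\le u\le u(z)$ on $B^j$, it follows that $\int_{B^j}fu=(16\pi+o(1))L$. For smooth $\varphi$ we conclude that
\[
\int\varphi|\na u|^2=\int\varphi u(f-h)+\frac12\int u^2\Delta\varphi=16\pi L\sum_j\varphi(\ka_j)+o(L).\qedhere
\]
\end{proof}

\section{Estimates of the localized energy}\label{s3}

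In this section $\la$ is fixed.

\subsection{Estimates at a fixed time}

Let
\[
\eta(y)=\Big(1+\frac{|y|^2}8\Big)^{-2},\qquad\theta(y)=-\frac12\,y\cdot\na\eta=\frac{2|y|^2}{8+|y|^2}\,\eta .
\]
A direct computation gives $|\na\eta|^2\le\theta\eta$. Given $a\in\overline\Om$ and $r>0$, we evaluate these weights at $y=(x-a)/r$. For a solution of \eqref{ell} we set
\begin{gather*}
D=\int\eta|\na u|^2dx,\qquad N=\int\eta f\,dx,\qquad J=\frac12D-N,\\
P=\int\theta f\,dx,\qquad Z^2=r^2\int\eta h^2dx+\int\theta|\na u|^2dx .
\end{gather*}

Cover the annulus $\rho\le|y|\le2\rho$ by a fixed number of discs of radius $\rho/4$ centred in it. On the doubled discs, $\theta$ is comparable to $\min\{\rho^2,\rho^{-4}\}$ and $\eta$ to $\min\{1,\rho^{-4}\}$. Lemma \ref{mass} $i)$ therefore gives
\begin{equation}\label{ann}
\int_{\rho\le|y|\le2\rho}\theta f\,dx\le C\min\{\rho,\rho^{-1}\}(1+Z)\quad\text{for all }\rho>0.
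\end{equation}
Summing over dyadic $\rho$, and using Lemma \ref{mass} $i)$ once more on $B_r(a)$, we get
\begin{equation}\label{PN}
P\le C(1+Z),\qquad N\le C(1+\sqrt D+Z).
\end{equation}
We call $(a,r)$ \emph{admissible} if $a\in\de\Om$ or $B_{2r}(a)\subset\Om$. For admissible pairs with $r\le r_0$, parts $ii)$ and $iii)$ of Lemma \ref{mass} give
\begin{equation}\label{centre}
\int_{B_r(a)}f\le C(Z+Z^2+P).
\end{equation}

\begin{proposition}\label{key}
There are $J_0,r_1>0$, depending on $\Om$ and $\la$, such that for every solution of \eqref{ell} and every admissible $(a,r)$ with $r\le r_1$,
\[
J\ge J_0\quad\Longrightarrow\quad P\le\tfrac16Z^2 .
\]
\end{proposition}

\begin{proof}
Otherwise there are solutions $(u_n,h_n)$ and admissible pairs $(a_n,r_n)$ with $r_n\to0$, $J_n\to\infty$ and $Z_n^2<6P_n$. By \eqref{PN} and \eqref{centre}, the quantities $Z_n$, $P_n$ and $\int_{B_{r_n}(a_n)}f_n$ are bounded. Define on $\R^2$
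\[
w_n(y)=u_n(a_n+r_ny)+\log(\la r_n^2).
\]
In $\Om_n=(\Om-a_n)/r_n$ we have $-\Delta w_n=e^{w_n}-g_n$, with $g_n$ bounded in $L^2_{loc}$. The bound on $Z_n$ controls $\int_{|y|>\rho}\eta|\na w_n|^2$ for each $\rho>0$. As $D_n\to\infty$,
\begin{equation}\label{conc}
\int_{B_{1/4}}|\na w_n|^2\to\infty .
\end{equation}

We may assume that either all $a_n$ lie on $\de\Om$, or none does. In the first case let $c_n=\log(\la r_n^2)$. Then $c_n\to-\infty$, and $w_n-c_n$ vanishes on a fixed proportion of $B_1\setminus B_{1/2}$. In the second case let $c_n$ be the mean of $w_n$ on this annulus. Then $c_n\le C$ by Jensen's inequality. In both cases $w_n-c_n$ is bounded in $H^1_{loc}(\R^2\setminus\{0\})$, so by (M),
\begin{equation}\label{MT}
e^{w_n-c_n}\ \text{ is bounded in }L^2_{loc}(\R^2\setminus\{0\}).
\end{equation}

Choose $\rho_n\in(1/2,1)$ such that $w_n-c_n$ is bounded in $H^1(\de B_{\rho_n})$, and let $\omega_n=B_{\rho_n}\cap\Om_n$. Then $|w_n-c_n|\le C$ on $\de\omega_n$. Let $p_n\ge0$ solve $-\Delta p_n=e^{w_n}$ in $\omega_n$ with zero boundary values. The function $q_n=w_n-c_n-p_n$ has bounded boundary values and $\Delta q_n=g_n$, so it is uniformly bounded. Thus
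\[
-\Delta p_n=V_ne^{p_n},\qquad V_n=e^{c_n+q_n}\le C .
\]
If $e^{w_n}$ were bounded in $L^2(\omega_n)$ along a subsequence, then $p_n$, and hence $w_n-c_n$, would be uniformly bounded in $\omega_n$. Testing the equation with $\zeta^2(w_n-c_n)$, where $\zeta$ is a cut-off for $B_{1/4}$, would contradict \eqref{conc}. Hence
\begin{equation}\label{L2}
\|e^{w_n}\|_{L^2(\omega_n)}\to\infty,
\end{equation}
and (BM1) implies
\begin{equation}\label{pi}
\int_{B_{r_n}(a_n)}f_n\ge\int_{\omega_n}e^{w_n}>\pi\quad\text{for $n$ large.}
\end{equation}

Suppose that $c_n$ is bounded along a subsequence. Then $a_n\notin\de\Om$, $\omega_n\supset B_{1/2}$ and $\int e^{p_n}\le C$. By (BM2), $p_n$ is bounded on $B_{1/4}$ along a further subsequence. Together with \eqref{MT}, this contradicts \eqref{L2}.

Therefore $c_n\to-\infty$. By \eqref{MT} and \eqref{ann}, $P_n\to0$, and so $Z_n\to0$. Now \eqref{centre} contradicts \eqref{pi}.
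\end{proof}

\subsection{Estimates along the flow}

Let $u$ solve \eqref{P} with $\|u_0\|_\infty\le A$. Constants now depend on $\Om,\la,A$ only. By the local theory there is $t_*>0$ such that $T>3t_*$, $|u|\le A+1$ up to time $3t_*$, and $E(u(t_*))\le C$. We decrease $r_1$ so that $r_1^2\le t_*$.

\begin{proposition}\label{morrey}
If $a\in\overline\Om$, $r\le r_1/2$, $t\ge2t_*$ and $t+r^2\le T$, then
\[
\int_{t-r^2}^t\int_{B_r(a)}\big(u_t^2+r^{-2}|\na u|^2\big)\le C .
\]
\end{proposition}

\begin{proof}
Let $T'=t+r^2$. For $0<\tau\le r_1^2$, consider $J,D,N,P,Z$ at time $T'-\tau$, with radius $\sqrt\tau$ and a fixed centre. Put $s=-\log\tau$. Since $u_t=0$ on $\de\Om$,
\[
\frac{dJ}{ds}=-\tau\int\eta u_t^2-\sqrt\tau\int u_t\,\na_y\eta\cdot\na u-\frac12\int\theta|\na u|^2+P .
\]
Because $|\na\eta|^2\le\theta\eta$, the second term is at most $\frac34\tau\int\eta u_t^2+\frac13\int\theta|\na u|^2$. With \eqref{PN} we obtain
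\begin{equation}\label{dJ}
\frac{dJ}{ds}\le P-\frac16Z^2\le C-\frac1{12}Z^2 .
\end{equation}

\noindent\textbf{Claim.} Suppose that for some $\tau_1\le r_1^2$ the centre is admissible with radius $\sqrt{\tau_1}$, and $D(\tau_1)\le C$. Then
\begin{equation}\label{dyad}
\int_\tau^{2\tau}(Z^2+D)\frac{d\tau'}{\tau'}\le C\quad\text{whenever }2\tau\le\tau_1 .
\end{equation}

Indeed, the centre is admissible with all smaller radii. By \eqref{dJ} and Proposition \ref{key}, $J\le\max\{J_0,J(\tau_1)\}\le C$ for all $\tau\le\tau_1$. Hence $D\le C+2N$, and \eqref{PN} yields $D+N\le C(1+Z)$. As $-J\le N$, we get $dJ/ds\le C-c(J^-)^2$. Since $J$ is finite for all large $s$, this forces $J\ge-C$. Integrating \eqref{dJ} proves the claim.

\medskip
By \eqref{Elow}, the energy is bounded above and below for $\tau\in[r_1^2/2,r_1^2]$. So $\|u_t\|\le C$ at some $\tau_1$ in this interval, and then $\|\na u\|\le C$ by \eqref{M1}. Thus \eqref{dyad} holds for all centres on $\de\Om$ and all $2\tau\le r_1^2/2$. Taking $\tau=r^2$ proves the proposition for $a\in\de\Om$.

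Now let $a\in\Om$, let $a'$ be a nearest boundary point, and put $\tau_0=\min\{|a-a'|^2/4,\,r_1^2/2\}$. Then $|a-a'|\le C\sqrt{\tau_0}$, so the weights $\eta$ centred at $a$ and at $a'$ are comparable for $\tau\ge\tau_0/4$. This settles the case $r^2\ge\tau_0/4$. It also provides $\tau_1\in[\tau_0/2,\tau_0]$ at which $D\le C$ for the centre $a$. The pair $(a,\sqrt{\tau_1})$ is admissible, so the claim settles the case $r^2<\tau_0/4$.
\end{proof}

\begin{proposition}\label{sup}
If $a\in\overline\Om$, $r\le r_1/2$, $t\ge3t_*$ and $t+r^2\le T$, then $f+|\na u|^2\le Cr^{-2}$ at $(a,t)$.
\end{proposition}

\begin{proof}
For $x\in\overline{B_r(a)}\cap\overline\Om$ and $t'\in[t-r^2,t]$ let
\[
\varrho(x,t')=\min\big\{r-|x-a|,\ \sqrt{t'-t+r^2}\big\}.
\]
For $k\geq0$ with $4^k\le r^2f(a,t)$, let $t_k$ be the first time at which $\max_x\varrho^2f=4^k$, and let $x_k$ be a maximum point. We claim that there are constants $k_0$ and $c>0$ such that
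\begin{equation}\label{cost}
\int_{t_{k-1}}^{t_k}\int_{B_r(a)}u_t^2\ge c\quad\text{for }k\ge k_0 .
\end{equation}
By Proposition \ref{morrey} this bounds the number of such $k$, and hence $r^2f(a,t)$.

If the claim fails, there is a sequence of solutions, cylinders and indices $k\to\infty$ along which the integral in \eqref{cost} tends to zero. Let $\delta=f(x_k,t_k)^{-1/2}=2^{-k}\varrho(x_k,t_k)$, so that $\delta\to0$, and let
\[
U_k(y,s)=u(x_k+\delta y,t_k+\delta^2s)+\log(\la\delta^2).
\]
For $|y|\le2^{k-1}$ and $-4^{k-1}\le s\le0$ we have $\varrho\ge\varrho(x_k,t_k)/2$, and hence $e^{U_k}\le4$. Also $U_k(0,0)=0$. By Proposition \ref{morrey}, for each fixed $\rho$ and $k$ large,
\begin{equation}\label{Uk}
\int_{-\rho^2}^0\int_{B_\rho}\big((\de_sU_k)^2+\rho^{-2}|\na U_k|^2\big)\le C .
\end{equation}
If $\dist(x_k,\de\Om)/\delta$ were bounded along a subsequence, \eqref{Uk} and boundary estimates for the heat equation would give $u(x_k,t_k)\le C$, which is false. So this ratio tends to infinity. By \eqref{Uk} and interior estimates, a subsequence of $U_k$ converges locally uniformly on $\R^2\times(-\infty,0]$ to a smooth solution of $U_s=\Delta U+e^U$ with $U(0,0)=0$.

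We may assume $(t_k-t_{k-1})/\delta^2\to\ell\in[0,\infty]$. Then $U_s=0$ for $-\ell<s<0$. If $\ell<\infty$, the definition of $t_{k-1}$ gives $e^{U(0,-\ell)}\le1/4$, a contradiction. If $\ell=\infty$, then $-\Delta U=e^U$, and $\na U\in L^2(\R^2)$ by \eqref{Uk}. Testing with a cut-off we find
\[
\int_{B_\rho}e^U\le C\|\na U\|_{L^2(B_{2\rho}\setminus B_\rho)}\to0\quad\text{as }\rho\to\infty,
\]
which is absurd. This proves \eqref{cost} and the bound on $f$.

In particular $f\le Cr^{-2}$ on $\Om\times[t-r^2,t]$. The gradient bound now follows from Proposition \ref{morrey} and the interior and boundary estimates for the heat equation at scale $r$.
\end{proof}

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}\label{s4}

\begin{proof}[Proof of Theorem \ref{t1}]
Proposition \ref{sup} with $r^2=\min\{r_1^2/4,T-t\}$ gives \eqref{typeI}. The time $T$ is lower semicontinuous by continuous dependence on the data. It is also upper semicontinuous. Indeed, if $T<\infty$ and the solutions with data $u_{0,n}\to u_0$ existed up to time $T+\varepsilon$, then \eqref{typeI} would bound them, and hence $u$, up to time $T$.

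Let $T<\infty$ and $\tau=T-t$. Comparison with $z'=\la e^z$ gives $\max f\ge1/\tau$, and $i)$ follows. The blow-up set is a non-empty closed subset of $\overline\Om$. For $t$ close to $T$ we have $|\na u|\le C\tau^{-1/2}$.

Let $\Gamma_\tau$ be the heat kernel of $\R^2$ and $\psi(\cdot,t)=\Gamma_\tau*u^+(\cdot,t)$. We have $(\de_t-\Delta)u^+\le\la e^{u^+}$ in $\R^2$, in the sense of distributions. The gradient bound gives
\[
|\psi-u^+|\le C,\qquad\psi_t\le\la\,\Gamma_\tau*e^{u^+}\le C_1e^{\psi}.
\]
Consequently, if $e^{-\psi(a,t)}>C_1(T-t)$ at a single time close to $T$, then $u$ is bounded near $a$ up to time $T$. This happens at every $a\in\de\Om$, because $\psi\le C$ there. So the blow-up set lies in $\Om$, and $u(a,t)\ge\log(1/\tau)-C$ at each blow-up point $a$.

Fix such a point, and let $s=-\log\tau$ and $w(y,s)=u(a+\sqrt\tau y,t)+\log(\la\tau)$. Then $w\le C$, $|w(0,s)|+|\na w|\le C$, and
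\[
w_s=\Delta w-\tfrac12y\cdot\na w+e^w-1 .
\]
Let $\gamma=e^{-|y|^2/4}$. The integral of $(\frac12|\na w|^2-e^w+w)\gamma$ over the rescaled domain is bounded. Its derivative is $-\int w_s^2\gamma$ plus boundary terms. These terms are integrable in $s$, since $|y|\ge ce^{s/2}$ on the boundary. Hence every limit point $W$ of $w(\cdot,s)$ as $s\to\infty$ is a stationary solution in $\R^2$, Lipschitz and bounded above. Multiplying its equation by $(y\cdot\na W+2-\frac12|y|^2)\gamma$ and integrating by parts gives $\int|y|^2|\na W|^2\gamma=0$. So $W$ is constant, and $W=0$. This proves $ii)$.

By $ii)$, $u(x,T-\tau/2)-u(x,T-\tau)\to\log2$ uniformly for $|x-a|\le\sqrt\tau$. Hence $\int_{T-\tau}^{T-\tau/2}\|u_t\|^2dt\ge c$ for all small $\tau$, and $iii)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We regard all quantities as functions of $\sigma=t/L_n$, keeping the notation $h_n=\de_tu_n$. Put $\mu_n(\sigma)=L_n^{-1}\en_n\,dx$ and $\mathcal E_n=E(u_n)/L_n$, so that $d\mathcal E_n/d\sigma=-\|h_n\|^2$.

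By \eqref{Elow} and Helly's theorem, a subsequence of $\mathcal E_n$ converges pointwise on $(0,\Sigma)$ to a non-increasing function $\mathcal E$ with values in $[0,C_0]$. By Fatou's lemma, $\liminf\|h_n(\sigma)\|<\infty$ for a.e.\ $\sigma$. At these times $\mathcal E(\sigma)/8\pi$ is an integer, by Proposition \ref{quant}. So $\mathcal E$ is a step function, which defines $\sigma_i$ and $m_i$.

Fix an interval $I$ on which $\mathcal E=8\pi m$. Then $\|h_n\|\to0$ in $L^2_{loc}(I)$. Along a subsequence, $\|h_n(\sigma)\|\to0$ for a.e.\ $\sigma\in I$. We call these times \emph{good}.

Let $\varphi\in C^2(\overline\Om)$ with $\de_\nu\varphi=0$. Such functions are dense in $C(\overline\Om)$. We have $\frac d{dt}\int\varphi\,\en=-\int\varphi u_t^2-\int u_t\na\varphi\cdot\na u$, so \eqref{sym} gives
\begin{equation}\label{weak}
\frac d{d\sigma}\int\varphi\,d\mu_n=-\int\varphi h_n^2+\int f_n\Delta\varphi+\frac12\iint G_{\na\varphi}\,(f_n-h_n)\otimes(f_n-h_n).
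\end{equation}
By \eqref{M2} and Lemma \ref{green},
\begin{equation}\label{equi}
\Big|\frac d{d\sigma}\int\varphi\,d\mu_n\Big|\le C_\varphi(1+\|h_n\|^2).
\end{equation}

Extract a subsequence along which $\mu_n$ converges at a countable dense set of good times. By \eqref{equi} and Proposition \ref{quant}, at every good time $\mu_n(\sigma)$ and $f_n(\sigma)$ converge to one and the same measure $\mu(\sigma)$. It belongs to the compact set $\{8\pi\sum_{j=1}^m\delta_{x_j}:x_j\in\overline\Om\}$. By \eqref{equi} again, $\mu$ extends to a continuous curve from $I$ to this set. For good times $\sigma'<\sigma''$, \eqref{weak} yields
\begin{equation}\label{lim}
\int\varphi\,d\mu(\sigma'')-\int\varphi\,d\mu(\sigma')=\lim_{n\to\infty}\int_{\sigma'}^{\sigma''}\Big(\int f_n\Delta\varphi+\frac12\iint G_{\na\varphi}\,f_n\otimes f_n\Big)d\sigma .
\end{equation}
The integrand is dominated by $C_\varphi(1+\|h_n\|^2)$, which converges in $L^1$. So Fatou's lemma applies in both directions.

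Fix any $\bar\sigma\in I$ and an atom $a$ of $\mu(\bar\sigma)$, of mass $8\pi k$. Choose $\varphi\ge0$ equal to $\varphi_a$ near $a$ and vanishing near the other atoms. Taking $\varphi$ to be a function of $\varphi_a$, supported near $a$, ensures $\de_\nu\varphi=0$. For $\sigma$ close to $\bar\sigma$, the measure $\mu(\sigma)$ has mass $8\pi k$ close to $a$, and the rest of its mass is close to the other atoms.

As $x\to a$ we have $\Delta\varphi(x)\to2$, and $G_{\na\varphi}(x,y)\to0$ for $y$ near the other atoms. The limit of $G_{\na\varphi}$ as $x,y\to a$ is given by Lemma \ref{green}. It follows from \eqref{lim} that $\sigma\mapsto\int\varphi\,d\mu(\sigma)$ is differentiable at $\bar\sigma$, with derivative
\[
16\pi k\ \text{ if }a\in\de\Om,\qquad16\pi k(1-k)\ \text{ if }a\in\Om .
\]
This function is non-negative and vanishes at $\bar\sigma$, so its derivative is zero. Hence $a\in\Om$ and $k=1$.

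Thus $\mu(\sigma)=8\pi\sum_j\delta_{\ka_j(\sigma)}$, with continuous and pairwise distinct $\ka_j(\sigma)\in\Om$. Given $b\in\R^2$, take $\varphi=b\cdot x$ near $\ka_j(\bar\sigma)$, and $\varphi=0$ near the other points and near $\de\Om$. Near $(\ka_j,\ka_j)$ the kernel $G_{\na\varphi}$ equals $b\cdot(\na_x+\na_y)K$, which is continuous. So \eqref{lim} gives
\[
8\pi\,b\cdot\frac{d\ka_j}{d\sigma}=64\pi^2\,b\cdot\Big(\frac12\na R(\ka_j)+\sum_{i\ne j}\na_xG(\ka_j,\ka_i)\Big),
\]
which is \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We write $\la,L$ for $\la_n,L_n$. Fix $r\le1$ such that the discs $B_{3r}(\ka_j(\sigma))$ are disjoint and contained in $\Om$ for every $\sigma\in[0,\Sigma]$. Choose continuous functions $\chi_j(x,\sigma)\ge0$ with $\sum_j\chi_j=1$ and $\chi_j=1$ on $B_{2r}(\ka_j(\sigma))$.

\emph{Step 1: choice of the data.} For $\alpha\in[0,2]^m$ let $u^\alpha$ be the solution with initial value
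\[
\sum_j4\alpha_j\log^+\frac r{\max\{|x-\ka_j(0)|,\sqrt\la\}} .
\]
Its initial energy in $B_r(\ka_j(0))$ is
\begin{equation}\label{Ej}
\alpha_j^2(8\pi L+16\pi\log r)-\int_{B_r(\ka_j(0))}f\ \le\ 8\pi\alpha_j^2L-ce^{2(\alpha_j-1)L}\ \le\ 8\pi L+C .
\end{equation}
Let $t(\alpha)$ be the first time in $[0,L\Sigma]$ at which
\begin{equation}\label{stop}
E(u^\alpha(t))-t/L\le8\pi mL-L^{3/4},
\end{equation}
and let $t(\alpha)=L\Sigma$ if there is none. By Theorem \ref{t1} $iii)$, $t(\alpha)$ is smaller than the existence time of $u^\alpha$. The left-hand side of \eqref{stop} is continuous in $(\alpha,t)$ and strictly decreasing in $t$. Hence $t(\alpha)$ is continuous, and so is
\[
\Theta_j(\alpha)=\int_\Om\chi_j\big(x,t(\alpha)/L\big)\,\la e^{u^\alpha(x,t(\alpha))}dx-8\pi .
\]
If $\alpha_j\in\{0,2\}$, then $t(\alpha)=0$ by \eqref{Ej}. So $\Theta_j<0$ for $\alpha_j=0$, and $\Theta_j>0$ for $\alpha_j=2$. The Poincar\'e--Miranda theorem provides $\alpha^n$ with $\Theta(\alpha^n)=0$.

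Put $u_n=u^{\alpha^n}$ and $t_n=t(\alpha^n)$, and consider any subsequence with $t_n/L\to\bar\sigma$. At time $t_n$ we have $M=8\pi m$, and hence $\|\na u_n\|^2\le CL$.

\emph{Step 2: the bubbles follow $\ka$ up to time $t_n$.} Suppose $t_n>0$. By \eqref{Ej} and \eqref{stop}, $E=8\pi mL+o(L)$ on all of $[0,t_n]$. Then each of the energies in \eqref{Ej} is $8\pi L+o(L)$. This forces $\alpha^n_j\to1$ and an initial mass $o(L)$, so $\mu_n(0)\rightharpoonup8\pi\sum_j\delta_{\ka_j(0)}$.

Moreover $\int_0^{t_n/L}\|h_n\|^2d\sigma\to0$, so \eqref{equi} controls $\mu_n$ up to both end points. If $\bar\sigma>0$, Theorem \ref{t2} applies on $(0,\bar\sigma)$ with a single interval. The limit curve starts from $\ka(0)$, and therefore equals $\ka$ by uniqueness for \eqref{ode}. Whether or not $\bar\sigma>0$, \eqref{equi} now gives
\begin{equation}\label{end}
L^{-1}|\na u_n(t_n)|^2\rightharpoonup16\pi\sum_j\delta_{\ka_j(\bar\sigma)} .
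\end{equation}

\emph{Step 3: $t_n=L\Sigma$.} We localize (M), as in \cite{CL2}. At time $t_n$ let $v=(u_n-L^{2/3})^+$. Then $\|v\|^2\le L^{-4/3}\int u_n^4\le CL^{2/3}$. For smooth $\zeta$ we have $\|\na(\zeta v)\|^2=\int\zeta^2|\na v|^2-\int v^2\zeta\Delta\zeta$. Applying (M) to $\zeta v$, we get
\begin{equation}\label{locMT}
\log\int_{\{\zeta=1\}}f_n\le-L+\frac1{16\pi}\int\zeta^2|\na u_n|^2+C_\zeta L^{2/3}.
\end{equation}

The mass outside $\bigcup_jB_r(\ka_j(\bar\sigma))$ tends to zero. This is obvious if $t_n=0$. Otherwise it follows from \eqref{end} and \eqref{locMT}, with $\zeta$ vanishing near the points $\ka_j(\bar\sigma)$. Since $\Theta(\alpha^n)=0$, the mass of each of these discs tends to $8\pi$. Applying \eqref{locMT} to cut-offs for the discs and summing, we obtain
\[
E(u_n(t_n))\ge8\pi mL-CL^{2/3}.
\]
So \eqref{stop} fails at $t_n$ for $n$ large. As the subsequence was arbitrary, $t_n=L\Sigma$ for all large $n$. Thus $T_n>L\Sigma$, and Step 2 gives \eqref{conv} on $(0,\Sigma)$.
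\end{proof}

\appendix
\section{A lemma on the Green function}

Cover $\de\Om$ by finitely many conformal charts $\Psi$, smooth up to the boundary, which map a piece of $\Om$ to a half-disc and the corresponding piece of $\de\Om$ to the real axis. For $a\in\de\Om$, the field $Y_a=(\Psi-\Psi(a))/\Psi'$ is holomorphic and tangent to $\de\Om$, with $Y_a(a)=0$ and $DY_a(a)=\mathrm{Id}$.

For $a\in\Om$ let $\varphi_a=\frac12|x-a|^2$. For $a\in\de\Om$ and $x$ near $a$ let $\varphi_a=\frac12(\xi^2+d^2)$, where $d=\dist(x,\de\Om)$ and $\xi$ is the arc length from $a$ to the projection of $x$ on $\de\Om$. Then $\de_\nu\varphi_a=0$, $\na\varphi_a(a)=0$ and $D^2\varphi_a(a)=\mathrm{Id}$. All these objects satisfy bounds which are uniform in $a$.

\begin{lemma}\label{green}
If $Y\in C^1(\overline\Om;\R^2)$ is tangent to $\de\Om$, then
\[
|G_Y(x,y)|\le C\min\Big\{\|Y\|_{C^1},\ \frac{\|Y\|_\infty}{|x-y|}\Big\}.
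\]
Suppose in addition that $Y=\na\varphi_a$ on $B_\rho(a)\cap\Om$, and let $x,y$ lie in this set. Then
\[
G_Y(x,y)=\begin{cases}-\dfrac1{2\pi}+O\Big(\dfrac\rho{\dist(a,\de\Om)}\Big)&\text{if }B_{2\rho}(a)\subset\Om,\\[2mm]
O(\rho)&\text{if $a\in\de\Om$ and $\rho$ is small.}\end{cases}
\]
\end{lemma}

\begin{proof}
The bound by $C\|Y\|_\infty/|x-y|$ follows from $|\na_xG|\le C/|x-y|$. Away from the boundary we use
\[
G_Y=-\frac{(Y(x)-Y(y))\cdot(x-y)}{2\pi|x-y|^2}+Y(x)\cdot\na_xK+Y(y)\cdot\na_yK,
\]
together with $|\na_xK(x,y)|\le C/\dist(x,\de\Om)$, which follows from the maximum principle in $y$.

It remains to treat $x,y$ in one boundary chart. Let $z=\Psi(x)$ and $w=\Psi(y)$. By odd reflection, $G-\frac1{2\pi}\log\frac{|z-\bar w|}{|z-w|}$ is smooth up to the real axis. The image $\tilde Y$ of $Y$ under $\Psi$ is real on the axis, so $\tilde Y(\bar z)=\overline{\tilde Y(z)}$ defines a Lipschitz extension. We get
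\[
G_Y=\frac1{2\pi}\,\mathrm{Re}\Big(\frac{\tilde Y(z)-\tilde Y(\bar w)}{z-\bar w}-\frac{\tilde Y(z)-\tilde Y(w)}{z-w}\Big)+O\big(|Y(x)|+|Y(y)|\big),
\]
which is bounded by $C\|Y\|_{C^1}$. If $Y=\na\varphi_a$ with $a\in\de\Om$, then $\tilde Y(z)-z$ has Lipschitz constant $O(\rho)$ within distance $O(\rho)$ of $\Psi(a)$. Both quotients are then $1+O(\rho)$.
\end{proof}

\end{document}
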